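\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{chunk}[theorem]{}

\newcommand{\kk}{\Bbbk}
\newcommand{\del}{\partial}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\hh}{\mathrm{H}}
\newcommand{\ph}{\varphi}
\newcommand{\ov}{\overline}
\newcommand{\op}{\rightsquigarrow}
\newcommand{\ext}[1]{\kk\langle #1\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mat}{Mat}
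\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\pr}{pr}

\title[Central elements in homotopy Lie algebras]{Central elements of high degree in homotopy Lie algebras of local rings via chain level operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article we construct, for each even integer $d\geq 4$, a commutative noetherian local ring whose homotopy Lie algebra has a nonzero central element of degree $d$. This disproves a conjecture of Jacobsson on the center of the homotopy Lie algebra, and its extension to the radical by Avramov and Halperin. The ring is assembled from modules on whose Koszul homology a cycle of degree $d-1$ acts freely. As an application, every finite dimensional graded vector space concentrated in positive even degrees occurs as the part of such a center in degrees at least two.
\end{abstract}

\maketitle

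\section*{Introduction}

The homotopy Lie algebra $\pi^*(R)$ of a local ring $R$ with residue field $\kk$ is a graded Lie algebra with universal envelope $\Ext_R(\kk,\kk)$. Its center has long been a link between homological algebra and the structure of $R$. If $R$ is the quotient of a local ring by a regular element in the square of the maximal ideal, then the associated cohomology operator defines a central element of degree two; see \cite{Av89}, and \cite{BGP} for recent work on the converse. The center lies in the radical, the sum of the solvable ideals. The radical was studied in \cite{AH,FHJLT}, and it is a main tool in Briggs' proof of Vasconcelos' conjecture on the conormal module \cite{Briggs}.

Jacobsson \cite{Jac} conjectured that the center of $\pi^*(R)$ is always concentrated in degrees one and two, and Avramov and Halperin \cite{AH} put forward the same statement for the radical. Both statements hold for complete intersections, where $\pi^{\geq3}(R)=0$, and for Golod rings, where $\pi^{\geq2}(R)$ is free. Both fail for DG algebras, because an exterior algebra on a generator of degree $d-1$ has a one dimensional homotopy Lie algebra in degree $d$. The issue is whether this can happen for a ring. To the best of our knowledge, the literature contains no local ring with a radical element of degree greater than two.

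In this paper we show that both conjectures are false. Over any algebraically closed field of characteristic different from two, and for every even $d\geq4$, Theorem~\ref{t:main} provides a complete local ring $R$ with a nonzero central element in $\pi^d(R)$. The element comes from a splitting at the chain level: a Koszul complex over $R$ is quasi-isomorphic, as a DG algebra, to a tensor product $Y\otimes_\kk\ext{y}$ with $y$ an exterior variable of degree $d-1$.

Our construction has a parallel in the chain level description of cohomology operators given by Ferraro, Moore and Pollitz \cite[Section 5]{FMP}, which goes back to Avramov and Buchweitz \cite{AB}. There an operator of degree two is encoded by left multiplication with a Koszul cycle of degree one. Questions about the operator become questions about DG modules over an exterior algebra, and free modules are those on which the operator has empty support. We work with cycles of any odd degree $j$: first we build modules on whose Koszul homology such a cycle acts freely, and then we build a ring out of them.

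Several ideas are borrowed. Generic forms in an exterior algebra are used to cancel homology, as in the work of Iyengar and Walker \cite{IW}. The required Betti numbers come from the pure resolutions of Eisenbud and Schreyer \cite{ES}, with one degree jump tending to infinity as in \cite{BEKS}. Complexes are turned into resolutions by extending them to the right, in the spirit of Bruns \cite{Bruns}.

Section~\ref{s:background} fixes notation and collects the facts we need. In Section~\ref{s:operators} we introduce operators of odd degree and construct a basic example, and in Section~\ref{s:prescribe} we show that the failure of such an operator to act freely can be prescribed. Section~\ref{s:approx} approximates complexes over a hypersurface by modules. The ring is defined in Section~\ref{s:ring}, where its Koszul complex is computed, and the applications are in Section~\ref{s:center}. A calculation with Betti numbers is left to Appendix~\ref{a:betti}.

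\section{Background and conventions}\label{s:background}

Throughout, $\kk$ is an algebraically closed field of characteristic different from two, and $j\geq3$ is an odd integer. Modules over noetherian rings are finitely generated. A complex is \emph{acyclic} if its homology is concentrated in degree zero.

\subsection*{Homotopy Lie algebras}

DG algebras are nonnegatively graded and graded commutative. Two of them are \emph{quasi-isomorphic} if they are joined by a chain of quasi-isomorphisms of DG $\kk$-algebras.

\begin{chunk}\label{c:pi}
Let $A$ be an augmented DG $\kk$-algebra with $\Tor^A(\kk,\kk)$ degreewise finite. The bar construction makes $\Tor^A(\kk,\kk)$ a Hopf algebra with divided powers. The linear forms of positive degree that vanish on products and on higher divided powers make up a graded Lie subalgebra $\pi^*(A)$ of $\Ext_A(\kk,\kk)$. We use the following standard facts; see \cite{Av84,AH86} and \cite[Chapter 10]{IFR}.
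\begin{enumerate}
\item Quasi-isomorphisms induce isomorphisms on $\pi^*$.
\item One has $\pi^*(A\otimes_\kk A')\cong\pi^*(A)\times\pi^*(A')$. If $\ext y$ is the exterior algebra on a variable of odd degree $j$, then $\pi^*(\ext y)$ is one dimensional and lies in degree $j+1$.
\item If $K$ is the Koszul complex on part of a minimal generating set of the maximal ideal of a local $\kk$-algebra $R$, then $\pi^{\geq2}(K)\cong\pi^{\geq2}(R)$.
\end{enumerate}
\end{chunk}

\subsection*{Koszul complexes}

Let $Q=\kk[[u_1,\ldots,u_n]]$, with maximal ideal $\n$, and let $E=Q\langle e_1,\ldots,e_n\mid\del e_i=u_i\rangle$. For $I\subseteq[n]=\{1,\ldots,n\}$ we write $u_I$ and $e_I$ for the products over $I$, taken in increasing order.

\begin{chunk}\label{c:koszul}
For a bounded complex $M$ of $Q$-modules set
\[
\K(M)=E\otimes_QM\quad\text{and}\quad\T(M)=\hh(\K(M))=\Tor^Q(\kk,M).
\]
Thus $\Lambda=\T(\kk)$ is the exterior algebra on $e_1,\ldots,e_n$. For $A\subseteq[n]$ set $P_A=Q/(u_i:i\in A)$. The surjection $P_A\to\kk$ identifies $\T(P_A)$ with the subalgebra $\Lambda_A$ generated by the $e_i$ with $i\in A$. We write $\pr_A$ for the projection onto $\Lambda_A$ that sends the other $e_i$ to zero.

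If $M$ is the completion of a graded module with a linear resolution, then $\T(M)\to\T(M/\n M)$ is injective. Indeed, every class is represented by a cycle with coefficients in the generating degree of $M$.
\end{chunk}

\begin{chunk}\label{c:phi}
Let $\ph\colon Q\to Q$ be the flat $\kk$-algebra map with $\ph(u_i)=u_i^2$, and let $\ph^*$ denote base change along $\ph$. There is a natural morphism of complexes of vector spaces
\[
\iota\colon\K(M)\to\K(\ph^*M),\qquad e_I\otimes x\mapsto u_Ie_I\otimes(1\otimes x).
\]
It is a quasi-isomorphism for $M=Q$, and hence for every module. It is also compatible with the products induced by a pairing of modules.
\end{chunk}

\begin{chunk}\label{c:acyclic}
We need the acyclicity lemma of Peskine and Szpiro \cite{PS} in the following form. Let $X$ be a complex of $Q$-modules in degrees $0,\ldots,p$ whose terms have depth at least $p$. If $\hh_i(X)$ has finite length for all $i>0$, then $X$ is acyclic.
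\end{chunk}

\subsection*{Modules over an exterior algebra}

\begin{chunk}\label{c:exterior}
Let $y$ have odd degree. For a finite dimensional graded $\ext y$-module $H$ set
\[
\Delta(H)=\{h\in H:yh=0\}/yH.
\]
Then $H$ is free if and only if $\Delta(H)=0$. In that case $H\cong\Hom_\kk(\ext y,V)$ for a graded vector space $V$, so $H$ is injective. Moreover, if $N$ is a DG $\ext y$-module, then every $\ext y$-linear map $\hh(N)\to H$ is induced by a morphism of DG modules $N\to H$. By adjunction, this reduces to the corresponding fact for complexes of vector spaces.
\end{chunk}

\section{Chain level operators of odd degree}\label{s:operators}

\begin{definition}
Let $P$ and $W$ be $Q$-modules. An \emph{operator} $\alpha\colon P\op W$ is a cycle
\[
\alpha=\sum_{|I|=j}e_I\otimes a_I\quad\text{in}\quad\K_j(\Hom_Q(P,W)).
\]
Left multiplication by $\alpha$ is a map $\K(P)\to\K(W)$ of degree $j$ that anticommutes with the differentials. An operator $\sum e_I\otimes b_I$ with source $W$ \emph{annihilates} $\alpha$ if $b_Ia_{I'}=0$ for all $I$ and $I'$.

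A \emph{system} is a module $W$ with an operator $\omega\colon W\op W$ that annihilates itself. Then $\K(W)$ is a DG module over $\ext y$, where $|y|=j$ and $y$ acts as $\omega$. We set $\Delta(W)=\Delta(\T(W))$. An \emph{input} to the system is an operator $\alpha\colon P\op W$ annihilated by $\omega$. It induces a map of degree $j$
\[
[\alpha]\colon\T(P)\to\Delta(W).
\]
\end{definition}

\begin{chunk}\label{c:adjoin}
Given an input $\alpha\colon P\op W$, the module $P\oplus W$ with the operator $\alpha+\omega$ is again a system. For each graded subspace $J\subseteq\T(P)$, the space $J\oplus\T(W)$ is a $\ext y$-submodule of $\T(P\oplus W)$. The long exact sequence for the differential $y$ gives an exact sequence
\[
0\to\coker([\alpha]|_J)\to\Delta(J\oplus\T(W))\to\ker([\alpha]|_J)\to0.
\]
In particular, $J\oplus\T(W)$ is free if and only if $[\alpha]$ maps $J$ bijectively onto $\Delta(W)$.
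\end{chunk}

\begin{chunk}\label{c:king}
Let $\mathcal A$ and $\mathcal B$ be vector spaces of the same finite dimension, and let $\Omega\to\Hom_\kk(\mathcal A,\mathcal B)$ be a linear map. Assume that $\dim\Omega\mathcal A'\geq\dim\mathcal A'$ for every subspace $\mathcal A'\subseteq\mathcal A$. Then, for some $r\geq1$, an element of $\Omega\otimes\Mat_r(\kk)$ induces an isomorphism $\mathcal A^r\to\mathcal B^r$.

This is King's semistability criterion \cite{King} for a generalized Kronecker quiver, combined with the theorem that semi-invariants of quivers are spanned by determinants \cite{DW}. Using block diagonal matrices, one may replace $r$ by any multiple.
\end{chunk}

\begin{proposition}\label{p:base}
Assume $n=2j$. There exist a system $W$, annihilated by a product of nonzero linear forms, and an input $\alpha\colon\kk\op W$ such that $[\alpha]\colon\Lambda\to\Delta(W)$ is surjective with kernel the ideal $(e_2,\ldots,e_n)$.
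\end{proposition}

\begin{proof}
We work with graded modules over $\kk[u_1,\ldots,u_n]$ and complete at the end. By \cite[Theorem 0.1]{ES}, for each $\nu\geq1$ there is a module of finite length with a pure resolution of type
\[
(0,1,\ldots,j-1,\ \nu+j,\ldots,\nu+2j).
\]
Take $\nu$ as in Lemma~\ref{l:betti}. Let $\mathfrak S$ be the group of signed permutations of the variables, and let $M'$ be the direct sum of the twists of this module by all elements of $\mathfrak S$. Then $M'$ is $\mathfrak S$-equivariant and has a pure resolution of the same type. Its top graded piece is $M'_\nu$.

The order of $\mathfrak S$ is divisible by every $\binom nc$. So by Lemma~\ref{l:betti} there are positive integers $b_c$ such that the Betti numbers $\beta_i$ of $M'$ satisfy
\begin{equation}\label{e:balance}
\sum_{i=0}^{j}\beta_{j+i}t^i=\sum_{i=0}^{j-1}\beta_it^i+\sum_{c=1}^jb_c\binom nc(1+t)^c.
\end{equation}
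Consider the equivariant module, generated in degree zero,
\[
M=M'\oplus\bigoplus_{1\leq|A|\leq j}P_A^{\,b_{|A|}}.
\]
For $0\leq i\leq j$, let $\mathcal A_i\subseteq\Lambda^i\otimes M_0$ be the part of $\T_i(M)$ of internal degree $i$. Let $\mathcal B_i=\T_{j+i}(M')$, which is a quotient of $\Lambda^{j+i}\otimes M'_\nu$. Then $\T(M)$ is the direct sum of all the $\mathcal A_i$ and $\mathcal B_i$, and \eqref{e:balance} says that $\dim\mathcal A_i=\dim\mathcal B_i$.

A linear map $M_0\to M'_\nu$ defines an endomorphism of $M$ that is killed by the variables, and any two such endomorphisms compose to zero. Hence each element of
\[
\Omega=\Lambda^j\otimes\Hom_\kk(M_0,M'_\nu)
\]
makes $M$ a system. It maps $\mathcal A_i$ to $\mathcal B_i$ and vanishes on $\mathcal B_i$.

We claim that $\Omega\to\Hom_\kk(\mathcal A_i,\mathcal B_i)$ satisfies the hypothesis of \ref{c:king}. For a subspace $X\subseteq\Lambda^i$, let $\Gamma(X)$ be the image of $(\Lambda^j\cdot X)\otimes M'_\nu$ in $\mathcal B_i$, and set
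\[
h(X)=\dim\bigl(\mathcal A_i\cap(X\otimes M_0)\bigr)-\dim\Gamma(X).
\]
One has $h(X+X')+h(X\cap X')\geq h(X)+h(X')$. Therefore the subspaces on which $h$ attains its maximum are closed under sums. Since $h$ is $\mathfrak S$-invariant, the largest of them is $\mathfrak S$-stable.

The representation $\Lambda^i$ of $\mathfrak S$ is irreducible: the sign changes act on the $e_I$ by distinct characters, and the permutations act transitively on the lines $\kk e_I$. As $h(0)=0=h(\Lambda^i)$, we get $h\leq0$. Now given $\mathcal A'\subseteq\mathcal A_i$, let $X$ be the smallest subspace with $\mathcal A'\subseteq X\otimes M_0$. Then $\Omega\mathcal A'=\Gamma(X)$, so $h(X)\leq0$ proves the claim.

Choose $r$ so that the conclusion of \ref{c:king} holds for all $i$. The elements of $\Omega\otimes\Mat_r(\kk)$ inducing an isomorphism $\mathcal A_i^r\to\mathcal B_i^r$ form a nonempty Zariski open set, so some $\omega$ does this for every $i$. With this operator, $M^r$ is a system and $\Delta(M^r)=0$.

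Write $M^r=P_{\{1\}}\oplus W$ by splitting off one of the listed summands. The coefficients of $\omega$ take values in $W$. Thus $W$ is a system, and the restriction of $\omega$ to $P_{\{1\}}$ is an input, which factors through an input $\alpha\colon\kk\op W$. By \ref{c:adjoin}, $[\alpha]$ maps $\kk\oplus\kk e_1$ bijectively onto $\Delta(W)$. Its kernel is therefore the ideal generated by a hyperplane of $\Lambda^1$. After a linear change of variables, this hyperplane is spanned by $e_2,\ldots,e_n$. Finally, each summand of $W$ is annihilated by a power of a nonzero linear form.
\end{proof}

\section{Prescribing the homology of an operator}\label{s:prescribe}

For the rest of the article set $m=2j-1$ and $n=2m$.

\begin{chunk}\label{c:basechange}
Let $A$ and $B$ be disjoint subsets of $[n]$ with $A\neq\emptyset$ and $|B|=m$. Pick $a\in A$ and apply Proposition~\ref{p:base} to the $2j$ variables indexed by $\{a\}\cup B$, with $u_a$ listed first. Extend scalars along the flat map from the power series ring in these variables to $P_{A\setminus\{a\}}$. This tensors Koszul homology with $\Lambda_{A\setminus\{a\}}$. We obtain a system $W_{A,B}$ and an input $\alpha\colon P_{A\cup B}\op W_{A,B}$ such that $[\alpha]$ is surjective and has the same kernel as $\pr_A\colon\Lambda_{A\cup B}\to\Lambda_A$.

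Fix a product $g$ of nonzero linear forms that is divisible by $u_1\cdots u_n$ and annihilates the finitely many modules $W_{A,B}$. Note that $gP_A=0$ for every nonempty $A$.
\end{chunk}

\begin{definition}
Let $P$ be a $Q$-module. A surjective graded linear map $q\colon\T(P)\to V$ is \emph{realizable} if there are a system $W$ with $gW=0$ and an input $\alpha\colon P\op W$ such that $[\alpha]$ is surjective and $\ker[\alpha]=\ker q$.
\end{definition}

\begin{lemma}\label{l:rules}
The following hold.
\begin{enumerate}
\item For $i=1,2$, let $q_i\colon\T(P_i)\to V_i$ be realizable and let $f_i\colon P\to P_i$ be a homomorphism. If $(q_1\T(f_1),q_2\T(f_2))\colon\T(P)\to V_1\oplus V_2$ is surjective, then it is realizable.
\item Let $q\colon\T(P\oplus P')\to V$ be realizable and injective on $\T(P')$, and assume $gP'=0$. Then the induced map $\T(P)\to V/q(\T(P'))$ is realizable.
\end{enumerate}
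\end{lemma}

\begin{proof}
For (1), take the direct sum of the two systems and compose their inputs with the $f_i$. For (2), let $\alpha\colon P\oplus P'\op W$ realize $q$, and use the restriction of $\alpha$ to $P'$ to make $P'\oplus W$ a system. By \ref{c:adjoin} one has $\Delta(P'\oplus W)=\Delta(W)/[\alpha](\T(P'))$. The restriction of $\alpha$ to $P$ is the required input.
\end{proof}

\begin{lemma}\label{l:projection}
If $1\leq|A|\leq m$, then $\pr_A\colon\T(\kk)\to\Lambda_A$ is realizable.
\end{lemma}

\begin{proof}
Choose $A'\supseteq A$ with $|A'|=m$. Choose $B$ disjoint from $A$ with $|B|=m$ and $A'\subseteq A\cup B$. By \ref{c:basechange}, both $\pr_{A'}\colon\T(\kk)\to\Lambda_{A'}$ and $\pr_A\colon\T(P_{A\cup B})\to\Lambda_A$ are realizable. Using the canonical maps from $P_{A'}$ to $\kk$ and to $P_{A\cup B}$, Lemma~\ref{l:rules}(1) shows that the surjection
\[
q\colon\T(\kk\oplus P_{A'})\to\Lambda_{A'}\oplus\Lambda_A,\qquad q(x,x')=(\pr_{A'}x+x',\ \pr_Ax'),
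\]
is realizable. It is injective on $\T(P_{A'})$, and $q(\T(P_{A'}))$ is the kernel of the map $(v',v)\mapsto\pr_Av'-v$. Now apply Lemma~\ref{l:rules}(2).
\end{proof}

For a finite dimensional graded vector space $J$ set $\chi(J)=\sum(-1)^i\dim J_i$.

\begin{theorem}\label{t:absorb}
Let $J\subseteq\T(\kk^r)$ be a graded subspace with $J_{>m}=0$ and $\chi(J)=0$. There exist a system $W$ with $gW=0$ and an input $\alpha\colon\kk^r\op W$ such that $J\oplus\T(W)$ is free over $\ext y$.
\end{theorem}

\begin{proof}
By \ref{c:adjoin}, we need a realizable map on $\T(\kk^r)$ whose restriction to $J$ is bijective. If $J=0$, take $W=0$. Otherwise let $s$ be the top degree of $J$; then $s\geq1$ because $\chi(J)=0$. We induct lexicographically on $(s,\dim J_s)$, for all $r$ at once.

Choose $\lambda\colon\kk^r\to\kk$ and a set $A$ with $|A|=s$ such that $\pr_A\T(\lambda)$ is nonzero on $J_s$. If $s=1$, then $J_0\neq0$, so a general $\lambda$ is also nonzero on $J_0$; in this case set $P'=0$. If $s\geq2$, set $P'=\bigoplus_{a\in A}P_{A\setminus\{a\}}$. In both cases $gP'=0$ and $\chi(\T(P'))=0$, and $\T(P')$ lies in degrees less than $s$.

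Write $P'/\n P'=\kk^{r'}$ and regard $J\oplus\T(P')$ as a subspace of $\T(\kk^{r+r'})$. Extend $\lambda$ to $\kk^{r+r'}$ by the sum of the last $r'$ coordinates. Then $q_1=\pr_A\T(\lambda)$ maps $J\oplus\T(P')$ onto $\Lambda_A$. The kernel $J'$ of this restriction satisfies
\[
\chi(J')=0,\qquad J'_{>s}=0,\qquad\dim J'_s=\dim J_s-1.
\]
By induction there is a realizable map $q_2$ on $\T(\kk^{r+r'})$ that is bijective on $J'$. Thus $(q_1,q_2)$ is bijective on $J\oplus\T(P')$. Its restriction to $\T(\kk^r\oplus P')$ is realizable, by Lemma~\ref{l:projection} and Lemma~\ref{l:rules}(1). Lemma~\ref{l:rules}(2) completes the induction.
\end{proof}

\begin{remark}
It is essential in what follows that $g$ does not depend on $J$. The subspace to which we apply Theorem~\ref{t:absorb} will be constructed from $g$.
\end{remark}

\section{Approximating complexes by modules}\label{s:approx}

Set $f=\ph(u_1g)$ and $\ov Q=Q/(f)$. For a complex $F$ of free $Q$-modules write $\ov F=\ov Q\otimes_QF$. A statement holds \emph{off the origin} if it holds after localizing at each prime other than $\n$.

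\begin{chunk}\label{c:C}
Let $\varepsilon_1,\ldots,\varepsilon_n$ be a basis of $Q^n$ and set $\theta=\sum u_i\varepsilon_i$. For $1\leq i\leq m$ let $C(i)$ be the complex
\[
0\to{\textstyle\bigwedge^0}Q^n\xrightarrow{\ \theta\wedge\ }{\textstyle\bigwedge^1}Q^n\xrightarrow{\ \theta\wedge\ }\cdots\xrightarrow{\ \theta\wedge\ }{\textstyle\bigwedge^i}Q^n\to0,
\]
placed in degrees $i,\ldots,0$. Projection onto the top term is a surjective morphism $C(i)\to\Sigma^iQ$. Off the origin, $C(i)$ is homotopy equivalent to a free module in degree zero. By \ref{c:acyclic}, it is acyclic.
\end{chunk}

\begin{chunk}\label{c:ulrich}
We use a simple case of the linear matrix factorizations of \cite{BH}. Write $u_1g=\ell_1\cdots\ell_b$ as a product of linear forms. For $i\in[n]$, consider the $b\times b$ matrix with $\ell_1,\ldots,\ell_b$ on the diagonal, $u_i$ on the superdiagonal, and zeros elsewhere. Its determinant is $u_1g$, and its cokernel becomes isomorphic to $Q/(u_1g)$ when $u_i$ is inverted.

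Let $L_0$ be the direct sum of these $n$ cokernels, and set $L=\ph^*L_0$. Then $L$ is a maximal Cohen--Macaulay $\ov Q$-module that has $\ov Q$ as a direct summand off the origin. The space $\T(L)$ lies in degrees $0$ and $1$, and $\chi(\T(L))=0$.

The complex $C(i)\otimes_QL_0$ is acyclic by \ref{c:acyclic}, so its homology has a linear resolution. Set $B(i)=\ph^*(C(i)\otimes_QL_0)$. By \ref{c:koszul} and \ref{c:phi}, there is a morphism from $B(i)$ to a direct sum of copies of $\ph^*\kk$ that is injective on $\T$.

The projection $B(i)\to\Sigma^iL$ induces a surjection on $\T$ with kernel
\[
J(i)=(\kk\otimes_QC(i)_{<i})\otimes_\kk\T(L).
\]
This space lies in degrees at most $i$, and it satisfies $\chi(J(i))=0$ and $\dim J(i)_1\geq2$.
\end{chunk}

\begin{proposition}\label{p:approx}
Let $X^\circ$ be a complex of free $\ov Q$-modules in degrees $0,\ldots,m$. There exist an acyclic complex $X$ of $\ov Q$-modules in the same degrees, a surjective morphism $X\to X^\circ$, and a morphism $\tau\colon X\to\ph^*\kk^r$ that together induce an isomorphism
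\[
\T(X)\xrightarrow{\ \cong\ }\T(X^\circ)\oplus J.
\]
Here $J\subseteq\T(\ph^*\kk^r)$ is a graded subspace with $J_{>m}=0$, $\chi(J)=0$ and $\dim J_1\geq2$.
\end{proposition}

\begin{proof}
Write $(-)^\vee=\Hom_{\ov Q}(-,\ov Q)$. Starting with $X=X^\circ$, we modify $X$ once for each $i=m,\ldots,1$. Before step $i$, it is a complex of maximal Cohen--Macaulay modules in degrees $0,\ldots,m$, and $\hh^l(X^\vee)$ vanishes off the origin for $l>i$.

The module $Z$ of cocycles of degree $i$ in $X^\vee$ consists of the morphisms $X\to\Sigma^i\ov Q$. Choose a nonempty finite generating set of $\n Z$, and compose its elements with the maps $\ov Q\to L$ given by generators of $L$. The composites assemble into a morphism $\psi\colon X\to\Sigma^iL^a$ with $a\geq1$. One has $\T(\psi)=0$, since $\n$ annihilates Koszul homology. The induced map $(L^\vee)^a\to\hh^i(X^\vee)$ is surjective off the origin, since there $\n Z=Z$ and $L$ has a free summand.

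Let $X'$ be the fiber product of $\psi$ and $B(i)^a\to\Sigma^iL^a$. There is a degreewise split exact sequence
\[
0\to X'\to X\oplus B(i)^a\to\Sigma^iL^a\to0.
\]
Thus $X'$ consists of maximal Cohen--Macaulay modules, it surjects onto $X$, and the two projections identify $\T(X')$ with $\T(X)\oplus J(i)^a$. Off the origin, $B(i)^\vee$ has cohomology only in degree zero. The dual sequence then shows that $\hh^l(X'^\vee)$ vanishes off the origin for $l\geq i$. Replace $X$ by $X'$.

After the last step, $X^\vee$ is exact in positive degrees off the origin. There its cocycle modules are maximal Cohen--Macaulay, by descending induction on the degree. As $\ov Q$ is Gorenstein, dualizing shows that $X$ is exact in positive degrees off the origin. Its terms have depth $n-1\geq m$, so $X$ is acyclic by \ref{c:acyclic}.

Finally, let $\tau$ be the map from $X$ to the direct sum of all the $B(i)^a$ that were used, followed by the morphisms of \ref{c:ulrich}. Then $J$ is the image of the direct sum of the spaces $J(i)^a$.
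\end{proof}

\section{The ring and its Koszul complex}\label{s:ring}

\begin{chunk}\label{c:z}
Set $z=u_1\ph(g)e_1$. This is a cycle in $\K(\ov Q)$, and the inclusion $\ext z\subseteq\K(\ov Q)$ is a quasi-isomorphism. Hence, for any bounded complex $F$ of free $Q$-modules, multiplication gives a quasi-isomorphism $\ext z\otimes_\kk\K(F)\to\K(\ov F)$. If $gM=0$, then $\ph^*M$ is a $\ov Q$-module and $z$ acts as zero on $\K(\ph^*M)$.
\end{chunk}

\begin{chunk}\label{c:D}
Set $F=C(j)$. Let $y$ be the basis element of $F_j$, and let $F'$ be the subcomplex $F_{<j}$. Consider the graded symmetric squares $S=\Sym^2F$ and $S'=\Sym^2F'$. Since $j$ is odd, $y^2=0$ and $S/S'\cong yF'$. Therefore
\[
D=Q\oplus F\oplus S/S'
\]
is a DG algebra, and $\kk\otimes_QD=(\kk\ltimes(\kk\otimes_QF'))\otimes_\kk\ext y$ with zero differential. By \ref{c:z} there is an isomorphism of graded algebras
\[
\T(\ov D)\cong Y'\otimes_\kk\ext y,\quad\text{where}\quad Y'=\ext z\otimes_\kk\bigl(\kk\ltimes(\kk\otimes_QF')\bigr).
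\]
The complexes $\ov F$ and $\ov S$ are acyclic by \ref{c:C} and \ref{c:acyclic}; here we use that $S$ is a direct summand of $F\otimes_QF$.
\end{chunk}

The Koszul homology of $\ov D$ has the form we want, but $\ov S/\ov{S'}$ is not acyclic. We replace it by an acyclic complex, and then supply multiples by $y$ of the classes that this creates.

\begin{construction}\label{con:G}
Let $\mathsf C$ be the mapping cone of the inclusion $\ov{S'}\subseteq\ov S$. It comes with a quasi-isomorphism $\mathsf C\to\ov S/\ov{S'}$ and an exact sequence
\[
0\to\ov S\to\mathsf C\to\Sigma\ov{S'}\to0.
\]
The complex $X^\circ=\Sigma\ov{S'}$ lies in degrees at most $2j-1=m$. Let $X$, $\tau$ and $J$ be as in Proposition~\ref{p:approx}, and set $G=\mathsf C\times_{X^\circ}X$. The exact sequence $0\to\ov S\to G\to X\to0$ shows that $G$ is acyclic.

The two projections give morphisms
\[
\rho\colon G\to\ov S/\ov{S'}\quad\text{and}\quad\tau\colon G\to\ph^*\kk^r.
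\]
On $\ov S$, the first is the canonical map and the second is zero. Since $\T(X)\to\T(X^\circ)$ is surjective, $\T(G)$ is the fiber product of $\T(\mathsf C)$ and $\T(X)$ over $\T(X^\circ)$. Hence $\rho$ and $\tau$ induce an isomorphism
\begin{equation}\label{e:TG}
\T(G)\xrightarrow{\ \cong\ }\T(\ov S/\ov{S'})\oplus J.
\end{equation}
\end{construction}

\begin{construction}\label{con:R}
Apply Theorem~\ref{t:absorb} to $\iota^{-1}(J)\subseteq\T(\kk^r)$, obtaining a system $(W,\omega)$ and an input $\alpha$. Set $N=\kk^r\oplus W$ and write $\alpha+\omega=\sum e_I\otimes v_I$.

The module $U=\hh_0(F)/g\hh_0(F)$ is generated by the elements $\varepsilon_I$ with $|I|=j$. The condition that $\alpha+\omega$ is a cycle says precisely that $\varepsilon_I\mapsto v_I$ respects the relations $\theta\wedge\varepsilon_{I'}$. Since also $gN=0$, the formula $\varepsilon_I\cdot x=v_I(x)$ defines a pairing $U\otimes_QN\to W\subseteq N$, and $U\cdot(U\cdot N)=0$. Base change gives a pairing
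\[
\ph^*U\otimes_Q\ph^*N\to\ph^*W
\]
with the same property.

The assignment $\varepsilon_I\mapsto u_I\otimes\varepsilon_I$, for $|I|\leq j$, is a morphism of complexes $F\to\ph^*F$. It induces a morphism $\sigma\colon\ov F\to\ph^*U$. On the complex of $\ov Q$-modules
\[
\widetilde R=\ov Q\oplus\ov F\oplus G\oplus\ph^*W
\]
define a graded commutative $\ov Q$-bilinear product, with unit $1\in\ov Q$, as follows. Two elements of $\ov F$ are multiplied in $\ov S\subseteq G$. The square of $G\oplus\ph^*W$ is zero. For $a\in\ov F$ and $(b,x)\in G\oplus\ph^*W$, set
\[
a\cdot(b,x)=\sigma(a)\cdot(\tau(b),x)\in\ph^*W.
\]
These products are morphisms of complexes. Since $\tau(\ov S)=0$ and $U\cdot(U\cdot N)=0$, every product of three elements of $\ov F\oplus G\oplus\ph^*W$ vanishes. So $\widetilde R$ is an acyclic DG algebra. We set
\[
R=\hh_0(\widetilde R).
\]
This is a module finite $\ov Q$-algebra, and it has a nilpotent ideal with quotient $\ov Q$. Thus $R$ is a complete noetherian local ring of dimension $n-1$ with residue field $\kk$. As $f\in\n^2$, the elements $u_1,\ldots,u_n$ are part of a minimal generating set of its maximal ideal.
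\end{construction}

\begin{theorem}\label{t:koszul}
The DG algebra $\K(R)$ is quasi-isomorphic to $Y\otimes_\kk\ext y$, where $|y|=j$ and $Y=Y'\ltimes V$ has zero differential. Here $V$ is a finite dimensional graded vector space with $\dim V_1\geq2$, on which $Y'$ acts through $\kk$.
\end{theorem}

\begin{proof}
Choose a graded subspace $H\subseteq\K(F)$ of cycles that maps bijectively to $\T(F)=\kk\otimes_QF$. Write $y$ for the element of $H_j$ that lifts $y$. By \ref{c:z}, we may regard $\ext z\otimes_\kk H$ as a subcomplex of $\K(\ov F)$, and
\[
\mathcal K=\ext z\oplus(\ext z\otimes_\kk H)\oplus\K(G)\oplus\K(\ph^*W)
\]
is a DG subalgebra of $\K(\widetilde R)$. The morphisms $\mathcal K\to\K(\widetilde R)\to\K(R)$ are quasi-isomorphisms.

Let $s\colon H\to\K(\ph^*U)$ be the map induced by $\sigma$. In $\mathcal K$ one has
\begin{equation}\label{e:product}
h\cdot(b,x)=s(h)\cdot(\tau(b),x)\quad\text{for }h\in H\text{ and }(b,x)\in\K(G)\oplus\K(\ph^*W),
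\end{equation}
and $zH$ annihilates $\K(G)\oplus\K(\ph^*W)$.

We first determine $s$ in homology. The morphism $F\to\ph^*F$ maps $F'$ into $\n\ph^*F$, so $s(H_{<j})$ consists of boundaries. Next, consider the cycle $\gamma_0=\sum_{|I|=j}e_I\otimes\varepsilon_I$ in $\K(\hh_0(F))$. It is nonzero modulo $\n$, so it is not a boundary, and its class spans the one dimensional space $\T_j(F)$. Its image under $\sigma$ is $\iota(\gamma_0)$. Hence $\gamma=s(y)$ is homologous to a nonzero scalar multiple of $\iota(\gamma_0)$.

Make $\K(\ph^*N)$ a DG $\ext y$-module by letting $y$ act as $\gamma$. Up to a nonzero scalar, $\iota$ identifies the action of $y$ on homology with that of $\alpha+\omega$ on $\T(N)$. By the choice of $W$, the submodule
\[
\mathcal F=J\oplus\T(\ph^*W)\subseteq\T(\ph^*N)
\]
is free, say $\mathcal F=V\otimes_\kk\ext y$. Since $j>1$, one has $\dim V_1\geq\dim J_1\geq2$.

Next we remove the boundaries. Define $s'$ by $s'(y)=\gamma$ and $s'(H_{<j})=0$. Let $\mathcal K'$ be $\mathcal K$ with $s$ replaced by $s'$ in \eqref{e:product} and all other products unchanged. To compare the two, choose a linear map $t$ of degree one on $H$ with $\del t=s'-s$. Let $\mathcal C$ be the contractible complex with basis $\widetilde h,\del\widetilde h$, where $h$ runs through a homogeneous basis of $H$ and $|\widetilde h|=|h|+1$. Extend $s$ to a morphism of complexes $H\oplus\mathcal C\to\K(\ph^*U)$ by $s(\widetilde h)=t(h)$.

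Let $\mathcal C$ multiply $\K(G)\oplus\K(\ph^*W)$ according to \eqref{e:product}, and let it annihilate $z$, $H$, $zH$ and $\mathcal C$. Then $\mathcal K\oplus\mathcal C$ is a DG algebra. Indeed, the new products are morphisms of complexes. Every triple product in the augmentation ideal with a factor in $\mathcal C$ vanishes, because $\tau(\ov S)=0$, $U\cdot(U\cdot N)=0$, and $z$ annihilates $\K(\ph^*N)$. This algebra contains $\mathcal K$. It also contains a copy of $\mathcal K'$, obtained by replacing each $h$ with $h+\del\widetilde h$. Both inclusions are quasi-isomorphisms.

It remains to simplify $\mathcal K'$. The module $\T(\ov S/\ov{S'})$ is free over $\ext z$, and $\mathcal F$ is free over $\ext y$. So \ref{c:exterior} provides morphisms
\[
p\colon\K(G)\to\T(\ov S/\ov{S'})\quad\text{and}\quad q\colon\K(\ph^*N)\to\mathcal F
\]
of DG modules over $\ext z$ and $\ext y$, respectively, such that $\hh(p)=\T(\rho)$ and $\hh(q)$ is a retraction onto $\mathcal F$. Let $\T(\ov D)=Y'\otimes_\kk\ext y$ act on $\mathcal F$ through $\ext y$. Define
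\[
\Psi\colon\mathcal K'\to\T(\ov D)\ltimes\mathcal F
\]
by sending each element of $\ext z\oplus(\ext z\otimes_\kk H)$ to its homology class, and by
\[
\Psi(b,x)=\bigl(p(b),\ q(\tau(b),x)\bigr)\quad\text{on }\K(G)\oplus\K(\ph^*W).
\]
By \eqref{e:TG}, $\Psi$ is a quasi-isomorphism of complexes.

We check that $\Psi$ is multiplicative. It is $\ext z$-linear, because $p$ is and $z$ annihilates $\K(\ph^*N)$. For $h,h'\in H$, the product $hh'$ is a cycle in $\K(\ov S)$. Thus $\tau(hh')=0$, and $p(hh')$ is the product of the classes of $h$ and $h'$ in $\T(\ov D)$. The products \eqref{e:product} are preserved, because $s'(H_{<j})=0$ and $q$ is $\ext y$-linear. The remaining products vanish on both sides. Finally,
\[
\T(\ov D)\ltimes\mathcal F=(Y'\otimes_\kk\ext y)\ltimes(V\otimes_\kk\ext y)=(Y'\ltimes V)\otimes_\kk\ext y.\qedhere
\]
\end{proof}

\section{The center of the homotopy Lie algebra}\label{s:center}

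\begin{lemma}\label{l:center}
For the algebra $Y$ in Theorem~\ref{t:koszul}, the center of $\pi^{\geq2}(Y)$ is zero.
\end{lemma}

\begin{proof}
Set $V^\sharp=\Hom_\kk(\Sigma V,\kk)$ and $\mathcal E=\Ext_{Y'}(\kk,\kk)$. The dual of the bar construction of $Y$ is the free product of that of $Y'$ with the tensor algebra on $V^\sharp$, the latter having zero differential. By the K\"unneth formula,
\[
\Ext_Y(\kk,\kk)=\bigoplus_{i\geq0}\mathcal E\otimes(V^\sharp\otimes\mathcal E)^{\otimes i}
\]
is the free product of $\mathcal E$ with that tensor algebra. The elements of $V^\sharp$ vanish on bar words of length at least two, so they belong to $\pi^*(Y)$.

Let $v\in V^\sharp$ be nonzero and homogeneous. Choose homogeneous bases of $V^\sharp$ and $\mathcal E$ containing $v$ and $1$, respectively. If $v\eta=\pm\eta v$, then comparing the words on both sides, letter by letter from the left, shows that $\eta$ is a polynomial in $v$. Since $\dim V_1\geq2$, there are two linearly independent choices of $v$ in $\pi^2(Y)$. A homogeneous element of positive degree that commutes with both is therefore zero.
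\end{proof}

\begin{theorem}\label{t:main}
Let $\kk$ be an algebraically closed field of characteristic different from two, and let $d\geq4$ be even. There exist a complete noetherian local $\kk$-algebra $R$ with residue field $\kk$, and a nonzero element $\zeta\in\pi^d(R)$, such that:
\begin{enumerate}
\item $\pi^{\geq2}(R)=\mathfrak g\times\kk\zeta$ for a graded Lie algebra $\mathfrak g$ with zero center;
\item $\zeta$ is central in $\pi^*(R)$, and hence in $\Ext_R(\kk,\kk)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $R$ be the ring in Construction~\ref{con:R} for $j=d-1$. By Theorem~\ref{t:koszul} and \ref{c:pi},
\[
\pi^{\geq2}(R)\cong\pi^{\geq2}(\K(R))\cong\pi^{\geq2}(Y)\times\pi^*(\ext y).
\]
The second factor is spanned by an element $\zeta$ of degree $d$. Together with Lemma~\ref{l:center}, this proves (1).

For $x\in\pi^1(R)$, the map $[x,-]$ is a derivation of $\pi^{\geq2}(R)$, so it preserves the center $\kk\zeta$. It also raises degrees by one. Hence $[x,\zeta]=0$, which proves (2).
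\end{proof}

\begin{corollary}
The conjectures of Jacobsson and of Avramov and Halperin are false. Moreover, no integer bounds the degrees of the central elements of $\pi^*(R)$ for all local rings $R$.
\end{corollary}

\begin{proof}
This follows from Theorem~\ref{t:main}, since the center is contained in the radical.
\end{proof}

\begin{corollary}
Let $Z$ be a finite dimensional graded $\kk$-vector space concentrated in positive even degrees. There is a complete local ring $R$ such that the part of the center of $\pi^*(R)$ in degrees at least two is isomorphic to $Z$.
\end{corollary}

\begin{proof}
Choose a homogeneous basis of $Z$. For a basis element of degree two take the ring $\kk[x]/(x^3)$, and for one of degree $d\geq4$ take the ring of Theorem~\ref{t:main}. Let $R$ be the completed tensor product of these rings. Then $\pi^*(R)$ is the product of their homotopy Lie algebras.
\end{proof}

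\begin{remark}
The ring in Theorem~\ref{t:main} has dimension $4d-7$, and its construction does not respect a grading. Our argument does not decide whether there are artinian or graded examples, examples in characteristic two, or central elements of odd degree greater than one.
\end{remark}

\appendix

\section{Betti numbers of pure resolutions}\label{a:betti}

This appendix contains the calculation used in Proposition~\ref{p:base}. Recall that $j$ is odd.

\begin{lemma}\label{l:betti}
Let $\beta_0,\ldots,\beta_{2j}$ be the Betti numbers of a nonzero graded module of finite length over $\kk[u_1,\ldots,u_{2j}]$ with a pure resolution of type
\[
(d_0,\ldots,d_{2j})=(0,1,\ldots,j-1,\ \nu+j,\ldots,\nu+2j).
\]
If $\nu$ is sufficiently large, then there are positive integers $\delta_1,\ldots,\delta_j$ with
\[
\sum_{i=0}^j\beta_{j+i}t^i-\sum_{i=0}^{j-1}\beta_it^i=\sum_{c=1}^j\delta_c(1+t)^c.
\]
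\end{lemma}

\begin{proof}
By the Herzog--K\"uhl equations \cite{HK}, the numbers $\beta_i$ are proportional to $\prod_{l\neq i}|d_l-d_i|^{-1}$. Recall that
\[
\int_0^1x^{a-1}(1-x)^b\,dx=\frac{b!}{a(a+1)\cdots(a+b)}.
\]
Hence, for a single constant $\kappa>0$,
\begin{align*}
\beta_i&=\kappa\binom{j-1}i\int_0^1x^{\nu+j-1-i}(1-x)^j\,dx&&\text{for }0\leq i<j,\\
\beta_{j+i}&=\kappa\binom ji\int_0^1x^{\nu+i}(1-x)^{j-1}\,dx&&\text{for }0\leq i\leq j.
\end{align*}
The left side of the asserted identity is therefore
\[
\kappa\int_0^1x^\nu(1-x)^{j-1}\Bigl((1+xt)^j-(1-x)(x+t)^{j-1}\Bigr)dx.
\]
Substitute $1+xt=(1-x)+x(1+t)$ and $x+t=(1+t)-(1-x)$. Since $j-1$ is even, the coefficient of $(1+t)^c$ is
\[
\delta_c=\kappa\int_0^1x^\nu(1-x)^{2j-1-c}\left(\binom jcx^c-(-1)^c\binom{j-1}c\right)dx.
\]
It is an integer, because the polynomial has integer coefficients. Clearly $\delta_0=0$. For $1\leq c\leq j$ one has $\binom jc>\binom{j-1}c$, while
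\[
\frac{\int_0^1x^{\nu+c}(1-x)^{2j-1-c}\,dx}{\int_0^1x^\nu(1-x)^{2j-1-c}\,dx}\longrightarrow1\quad\text{as }\nu\to\infty.
\]
Thus $\delta_c>0$ for all large $\nu$.
\end{proof}

\end{document}
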